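\documentclass[leqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,times}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}_2}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Non-uniform growth in residually finite groups]{Non-uniform growth in finitely presented residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether every group of exponential growth has uniform exponential growth. Wilson found counterexamples that are residually finite but not finitely presented. Sauer and Schesler found one that is finitely presented but simple. We construct a counterexample that is both finitely presented and residually finite, and that has Kazhdan's property~(T). It is the group generated by the elementary matrices over an explicit algebra of operators that move letters between six stacks. We also give a short proof that the infimal growth rate of the elementary group of rank $2m$ over a finitely generated algebra of characteristic two is $O(\log m/m)$.
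\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite symmetric set $U$ generates a group $G$, and write $U^n$ for the set of products of $n$ elements of $U$. The \emph{exponential growth rate} of $U$ is
$$\omega(U)=\lim_{n\to\infty}\frac1n\log|U^n|.$$
If it is positive for one generating set, then it is positive for all of them, and $G$ has \emph{exponential growth}. This growth is \emph{uniform} if the infimum of $\omega(U)$ over all finite symmetric generating sets is positive, and \emph{non-uniform} otherwise.

Gromov asked whether exponential growth is always uniform \cite{Gro}. The answer is positive for hyperbolic groups \cite{Kou}, linear groups \cite{EMO,BG}, elementary amenable groups \cite{Osi} and subgroups of mapping class groups \cite{Man}. Legaspi and Steenbock showed that a hereditary form of uniform growth passes to small cancellation quotients of groups acting acylindrically on hyperbolic spaces \cite{LS}. The first groups of non-uniform exponential growth are due to Wilson \cite{Wil}. They act faithfully on locally finite rooted trees, so they are residually finite, but they are not finitely presented. Finitely presented examples remained unknown until Sauer and Schesler proved that Thompson's group $V$ is one \cite[Theorem~A]{SS}. This group is infinite and simple. They also obtained an acylindrically hyperbolic example with property~(T), as a common quotient of infinitely many groups \cite[Theorem~B]{SS}, which answers the question motivating \cite{LS}.

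To our knowledge, Gromov's question has remained open for groups that are both finitely presented and residually finite. These are the fundamental groups of the closed manifolds whose universal cover is a limit of finite covers.

\subsection{A finitely presented residually finite example.}
We answer the question for this class.

\begin{thm}\label{IT:essence}
There is a finitely presented, residually finite group with property~\textup{(T)} that has non-uniform exponential growth.
\end{thm}

The group is easy to describe.

\textit{Stacks}. A \emph{configuration} is a $6$-tuple $u=(u_1,\dots,u_6)$ of finite, possibly empty, words over $\{0,1\}$. We call $u_i$ the $i$-th \emph{stack} of $u$. The \emph{length} $|u|$ is the total number of letters. Configurations form a monoid $\Omega$ under stackwise concatenation. Let $\mathcal V$ be the vector space over $\F$ with basis $\Omega$. Each $u\in\Omega$ defines two linear operators on $\mathcal V$:
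$$x_u(w)=uw,\qquad y_u(z)=\begin{cases}w&\text{if }z=uw,\\0&\text{if }z\notin u\Omega.\end{cases}$$
The \emph{stack algebra} is
$$R=\operatorname{span}\{\,x_uy_v\;:\;u,v\in\Omega,\ |u|=|v|\,\}.$$

\textit{Elementary groups}. For a unital ring $B$, let $\EL_n(B)$ be the subgroup of $\GL_n(B)$ generated by the elementary matrices $E_{pq}(b)$, where $p\ne q$ and $b\in B$. It is a quotient of the Steinberg group $\St_n(B)$.

\textit{Main theorem}. Theorem \ref{IT:essence} is contained in the next statement.

\begin{thm}\label{IT:main}
Let $n\ge 6$ and $G=\EL_n(R)$.
\begin{enumerate}[label=(\roman*)]
\item The map $\St_n(R)\to G$ is an isomorphism, and $G$ is finitely presented.
\item The group $G$ is residually finite, has property~\textup{(T)} and has exponential growth.
\item For every $\ell\ge1$, there is a finite symmetric generating set $U_\ell$ of $G$ with
$$\omega(U_\ell)\le C\,\ell^5\,2^{-\ell},$$
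where $C$ is a universal constant.
\end{enumerate}
\end{thm}

\begin{rem}
The cardinality of $U_\ell$ tends to infinity. Also, $G$ has an infinite ascending chain of finite direct factors, see Section \ref{S:proof}. So it is neither virtually torsion-free nor acylindrically hyperbolic. In particular, we do not answer the question in \cite{SS} of whether a group of finite virtual cohomological dimension can have non-uniform exponential growth.
\end{rem}

\begin{quest}
Is there a finitely presented residually finite group of non-uniform exponential growth that is torsion-free? Is there one that is acylindrically hyperbolic?
\end{quest}

\subsection{Growth in large rank.}
Sauer and Schesler proved that, for every finitely generated ring $B$, the infimal growth rate of $\EL_{d}(B)$ is $O(d^{-\beta})$ as $d$ runs through the powers of two. Here $\beta$ is any number below a threshold close to $0.2326$, which comes from Grigorchuk's group \cite[Theorem~D]{SS}. We use the following estimate instead. It is explicit in the number of generators of $B$, and its proof only involves symmetric groups.

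\begin{prop}\label{IP:growth}
Let $B$ be a unital $\F$-algebra generated by $s$ elements, and let $m\ge3$. Then $\EL_{2m}(B)$ has a finite symmetric generating set $U$, containing the identity, with
$$\omega(U)\le\frac{(s+3)\log2+2\log m}{m-2}.$$
\end{prop}

The idea of placing non-commuting generators far apart in a Schreier graph goes back to Bartholdi and Erschler \cite{BE}. Its use for matrix groups, with several rows of coordinates, is taken from \cite{SS}.

\subsection{Strategy of proof.}
We need a single ring whose elementary groups have, in disguise, arbitrarily large rank. A non-zero ring isomorphic to its own ring of $2\times2$ matrices would do, but it has no non-zero finite quotient. The stack algebra has a similar property \emph{up to finite direct factors}: for every $\ell$,
$$R\cong F_\ell\times M_{2^\ell}(B_\ell),$$
where $F_\ell$ is finite and $B_\ell$ has $O(\ell^5)$ generators (Proposition \ref{P:split}). The finite factors do not affect growth rates, so Proposition \ref{IP:growth} applies. They are also what makes $R$ residually finite.

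The main difficulty is the finite presentation of $G$. We first prove that the algebra $R$ is finitely presented (Section \ref{S:fp}). This is why we use six stacks: each defining relation leaves one stack untouched, and that stack serves as a buffer. The argument is inspired by the finite presentability of kernels of maps from products of free groups to $\Z$, see \cite{BB}. By a theorem of Krsti\'c and McCool, $\St_n(R)$ is then finitely presented, while $\EL_n(R)$ is residually finite. We prove that these two groups coincide. To do so, we bound the stable rank of $R$ (Section \ref{S:sr}), which identifies the kernel of $\St_n(R)\to\EL_n(R)$ with $K_2(R)$. Then we deduce $K_2(R)=0$ from the Farrell--Jones conjecture for $\Z^5$, which is a theorem (Section \ref{S:K}).

Steinberg groups have recently supplied finite presentations in two related settings. OpenAI used one to construct an infinite finitely presented residually finite $2$-group \cite{OA}. Khanh proved that the unit group of the binary Leavitt algebra over $\F$ is a Steinberg group, and deduced that it is finitely presented \cite{Kha}. We do not use the results of these papers.

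\section{Stacks and elementary groups}\label{S:prelim}

This section fixes notation and records the facts on elementary groups that we quote.

\subsection{The stack algebra.}
The \emph{degree} of $u\in\Omega$ is $\deg u=(|u_1|,\dots,|u_6|)\in\N^6$. For $\mu\in\Z^6$, we write $|\mu|$ for the sum of its coordinates, and we order $\Z^6$ coordinatewise. We say that $u$ is a \emph{prefix} of $z$ if $z\in u\Omega$. The twelve configurations of length one are the \emph{letters}. Each of them belongs to one stack. Let $\mathcal V_N$ be the span of the configurations of length $N$. It has dimension $2^N\binom{N+5}{5}$.

\begin{lem}\label{L:basis}
Let $u,v\in\Omega$.
\begin{enumerate}[label=(\roman*)]
\item We have $x_ux_v=x_{uv}$ and $y_uy_v=y_{vu}$.
\item If for some $i$ neither of $u_i,v_i$ is a prefix of the other, then $y_vx_u=0$. Otherwise $y_vx_u=x_sy_t$, where $vs=ut$ is the configuration whose $i$-th stack is the longer of $u_i,v_i$.
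\item The operators $x_uy_v$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Assertions (i) and (ii) follow by evaluating on $\Omega$. Consider a non-empty sum of distinct operators $x_uy_v$, and choose $v_0$ of minimal length among the $v$ that occur. The value of the sum at $v_0$ is the sum of the $u$ for which $x_uy_{v_0}$ occurs. It is not zero.
\end{proof}

Thus all the $x_uy_v$ together span an algebra $T$, graded by $\Z^6$, in which $x_uy_v$ has degree $\deg u-\deg v$. Operators attached to different stacks commute, and $T$ is the sixth tensor power of the binary Cohn algebra. Transposition with respect to the basis $\Omega$ exchanges $x_u$ and $y_u$. Let $T_n$ be the span of the $x_uy_v$ with $|u|-|v|=n$. Then $T_mT_n\subset T_{m+n}$. In particular $R=T_0$ is a unital algebra. It preserves each $\mathcal V_N$.

An element of $R$ has \emph{depth at most $r$} if it is a sum of terms $x_uy_v$ with $|u|=|v|\le r$. The \emph{projection onto} a subset of $\Omega$ is the operator that fixes this subset and kills all other configurations. For instance, $x_uy_u\in R$ is the projection onto $u\Omega$. For $I\subset\{1,\dots,6\}$, the element
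$$q_I=\prod_{i\in I}\Big(1-\sum_{\alpha\text{ letter of stack }i}x_\alpha y_\alpha\Big)\in R$$
is the projection onto the configurations whose stacks in $I$ are empty.

\subsection{Elementary groups.}
A unital ring $B$ has \emph{stable rank at most $s$} if, whenever $a_1B+\dots+a_{s+1}B=B$, there are $t_1,\dots,t_s\in B$ with
$$(a_1+a_{s+1}t_1)B+\dots+(a_s+a_{s+1}t_s)B=B.$$

\begin{thm}\label{T:quoted}
Let $B$ be an associative unital ring.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite[Theorem~3]{KM}} If $B$ is a finitely presented ring and $n\ge4$, then $\St_n(B)$ is finitely presented.
\item \textup{\cite{ST}} If $B$ has stable rank at most $s$ and $n\ge s+3$, then the kernel of $\St_n(B)\to\EL_n(B)$ is isomorphic to $K_2(B)$.
\item \textup{\cite{EJ}} If $B$ is a finitely generated ring and $n\ge3$, then $\EL_n(B)$ has property~\textup{(T)}.
\end{enumerate}
\end{thm}

\section{A finite presentation of the stack algebra}\label{S:fp}

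\begin{prop}\label{P:fp}
The algebra $R$ is finitely presented on the $144$ generators $x_\alpha y_\beta$, where $\alpha$ and $\beta$ are letters.
\end{prop}

Let $\mathcal F$ be the free unital $\F$-algebra on symbols $g_{\alpha\beta}$. We map it to $R$ by $g_{\alpha\beta}\mapsto x_\alpha y_\beta$. An element of $\mathcal F$ \emph{avoids} a stack if no letter of this stack appears as an index in it. Let $\widetilde R$ be the quotient of $\mathcal F$ by all polynomials of degree at most $3$ that vanish in $R$ and avoid at least one stack. There are finitely many such polynomials. We prove that $\widetilde R\to R$ is an isomorphism.

Every identity of $R$ of degree at most $3$ that involves at most five letters holds in $\widetilde R$. In particular, the following hold in $\widetilde R$.
\begin{enumerate}[label=(R\arabic*)]
\item If $\beta$ and $\gamma$ belong to the same stack, then $g_{\alpha\beta}g_{\gamma\delta}$ equals $g_{\alpha\delta}$ if $\beta=\gamma$, and $0$ otherwise.
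\item If $g_{\alpha\beta}$ avoids the stacks of $\lambda$ and $\mu$, then it commutes with $g_{\lambda\mu}$.
\end{enumerate}
Fix a letter $o$, and let $p$ be the idempotent $g_{oo}\in\widetilde R$.

\begin{lem}\label{L:corner}
There is an algebra homomorphism $\phi\colon\widetilde R\to p\widetilde Rp$ with $\phi(1)=p$ such that
\begin{equation}\label{E:phi}
\phi(f)=g_{o\lambda}\,f\,g_{\lambda o}
\end{equation}
whenever the polynomial $f$ avoids the stack of the letter $\lambda$. It lifts the map $r\mapsto x_o\,r\,y_o$ of $R$.
\end{lem}

\begin{proof}
Let $g$ be a generator that avoids the stacks of $\lambda$ and $\mu$. By (R1) and (R2),
$$g_{o\lambda}\,g\,g_{\lambda o}=g_{o\mu}g_{\mu\lambda}\,g\,g_{\lambda o}=g_{o\mu}\,g\,g_{\mu\lambda}g_{\lambda o}=g_{o\mu}\,g\,g_{\mu o}.$$
So \eqref{E:phi} defines $\phi(g)\in p\widetilde Rp$ independently of $\lambda$. Extend $\phi$ to a homomorphism $\mathcal F\to p\widetilde Rp$ with $\phi(1)=p=g_{o\lambda}g_{\lambda o}$. If $f$ and $f'$ avoid the stack of $\lambda$, then
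$$(g_{o\lambda}fg_{\lambda o})(g_{o\lambda}f'g_{\lambda o})=g_{o\lambda}fg_{\lambda\lambda}f'g_{\lambda o}=g_{o\lambda}ff'g_{\lambda o}.$$
Hence \eqref{E:phi} holds for every polynomial avoiding this stack. Each defining relation avoids some stack, so $\phi$ kills it and descends to $\widetilde R$. Finally, in $R$ the element $x_oy_\lambda\,g\,x_\lambda y_o$ equals $x_o\,g\,y_o$, and the map $r\mapsto x_ory_o$ is multiplicative.
\end{proof}

For letters $\alpha,\beta$ and $r\in\widetilde R$, put
$$\Phi_{\alpha\beta}(r)=g_{\alpha o}\,\phi(r)\,g_{o\beta}.$$
This linear map lifts $r\mapsto x_\alpha ry_\beta$, and $\Phi_{\alpha\beta}(1)=g_{\alpha\beta}$.

\begin{lem}\label{L:Phi}
Let $\alpha,\beta,\gamma,\delta$ be letters and $r\in\widetilde R$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha,\delta$ belong to the same stack, then $g_{\gamma\delta}\Phi_{\alpha\beta}(r)$ is $\Phi_{\gamma\beta}(r)$ or $0$. Otherwise it is $\Phi_{\gamma\beta}(g_{\alpha\delta}r)$.
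\item If $\alpha,\gamma$ belong to different stacks, then $\Phi_{\alpha\beta}\Phi_{\gamma\delta}=\Phi_{\gamma\beta}\Phi_{\alpha\delta}$. If $\beta,\delta$ belong to different stacks, then $\Phi_{\alpha\beta}\Phi_{\gamma\delta}=\Phi_{\alpha\delta}\Phi_{\gamma\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a letter $\lambda$ outside the stacks of $\alpha,\beta,\gamma,\delta,o$. The first case of (i) is (R1). In the second case, the identity
$$g_{\gamma\delta}g_{\alpha o}=g_{\gamma\lambda}g_{\alpha\delta}g_{\lambda o}$$
holds in $R$, where both sides equal $x_\gamma x_\alpha y_\delta y_o$. It involves at most five letters, so it holds in $\widetilde R$. Its right side is $g_{\gamma o}\phi(g_{\alpha\delta})$. Multiplying on the right by $\phi(r)g_{o\beta}$ gives (i).

For (ii), we expand
$$\Phi_{\alpha\beta}\Phi_{\gamma\delta}(r)=g_{\alpha o}\phi(g_{\gamma o})\cdot\phi^2(r)\cdot\phi(g_{o\delta})g_{o\beta}.$$
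The first factor is $g_{\alpha\lambda}g_{\gamma o}g_{\lambda o}$, whose image in $R$ is $x_\alpha x_\gamma y_oy_o$. If $\alpha,\gamma$ belong to different stacks, this image is symmetric in $\alpha$ and $\gamma$. The resulting identity is cubic and involves at most four letters, so it holds in $\widetilde R$. The last factor is $g_{o\lambda}g_{o\delta}g_{\lambda\beta}$, with image $x_ox_oy_\delta y_\beta$, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:fp}]
Let $u=\alpha_1\cdots\alpha_n$ and $v=\beta_1\cdots\beta_n$ be products of $n\ge0$ letters. Put
$$g(u,v)=\Phi_{\alpha_1\beta_1}\cdots\Phi_{\alpha_n\beta_n}(1)\in\widetilde R.$$
Two spellings of a configuration differ by exchanges of adjacent letters from different stacks. By Lemma \ref{L:Phi}(ii), the element $g(u,v)$ therefore depends only on $u$ and $v$. Its image in $R$ is $x_uy_v$.

The span $M$ of these elements contains $1$ and is preserved by every $\Phi_{\alpha\beta}$. We claim that $g_{\gamma\delta}\,g(u,v)\in M$ for all letters $\gamma,\delta$. For $n=0$, this holds as $g_{\gamma\delta}=g(\gamma,\delta)$. The general case follows by induction on $n$ from Lemma \ref{L:Phi}(i). Hence $M=\widetilde R$. So a spanning family of $\widetilde R$ maps bijectively onto a basis of $R$, and $\widetilde R\to R$ is an isomorphism.
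\end{proof}

\section{Stable rank}\label{S:sr}

\begin{prop}\label{P:sr}
The ring $R$ has stable rank at most $3$.
\end{prop}

We first show that finitely many elements of $R$ are block diagonal, with finite blocks, away from a small set of configurations. This is modelled on almost finiteness of \'etale groupoids \cite{Mat}. Linear algebra solves the problem on the blocks. The error on the small set is then absorbed by a linear dependence between two of the given elements.

\subsection{Finite blocks.}

\begin{df}
An idempotent $e\in R$ is \emph{$n$-small} if $e=\theta'\theta$ for some $\theta\in T_{-n}$ and $\theta'\in T_n$.
\end{df}

\begin{lem}\label{L:blocks}
Let $r,n\ge0$. There are a finite semisimple subalgebra $D\subset R$ containing $1$, and an $n$-small idempotent $e\in D$, such that $(1-e)a\in D$ for every $a\in R$ of depth at most $r$.
\end{lem}

\begin{proof}
Let $K=2r+n+4$. Let $P_1$ be the set of binary words of length $K-r$ that have only zeros in the positions $r+1,\dots,K-r$. Let $P_2$ be the set of binary words of length $M$ that do not contain $0^K$. The proportion of $P_2$ in $\{0,1\}^M$ is at most $(1-2^{-K})^{\lfloor M/K\rfloor}$. We fix $M$ so large that it is at most $2^{-n-4}$. Then, for $j=1,2$, there is an injection $c_j$ from $P_j$ to binary words that shortens every word by exactly $n+4$ letters.

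A configuration is \emph{bad} if one of its stacks begins with a word of $P_1\cup P_2$, and \emph{good} otherwise. Let $e$ be the projection onto the bad configurations.

\textbf{Step 1.} \emph{The idempotent $e$ is $n$-small.} Order the twelve pairs $(i,j)$ with $1\le i\le6$ and $1\le j\le2$, and label them by distinct binary words of length $4$. Given a bad configuration, take the first pair $(i,j)$ such that the $i$-th stack begins with a word $f\in P_j$. Replace this prefix by $c_j(f)$. Then put the label of $(i,j)$ in front of the first stack. This map lowers the length by $n$. It is injective, since we can read the label and then undo $c_j$.

Extend the map by zero on good configurations to a linear operator $\theta$. The projection onto the configurations with a given first pair is a polynomial in the projections $x_uy_u$. So $e\in R$ and $\theta\in T_{-n}$. By injectivity, the transpose $\theta'\in T_n$ satisfies $\theta'\theta=e$.

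\textbf{Step 2.} \emph{The algebra $D$.} Cut each stack of a configuration $z$ just before the first occurrence of $0^K$, or at its end if there is none. This writes $z=uw$. We call $u$ the \emph{head} and $w$ the \emph{tail} of $z$, and we let $I(z)$ be the set of indices $i$ such that $w_i$ is empty.

For $I\subset\{1,\dots,6\}$, let $\Omega_I$ be the set of configurations whose stacks in $I$ are empty and whose other stacks begin with $0^K$. Let $p_I\in R$ be the projection onto $\Omega_I$. Let $W(N,I)$ be the set of configurations $u$ of length $N$ such that no $u_i$ contains $0^K$ and, for $i\notin I$, the word $u_i$ does not end in $0$. The configurations $z$ with $I(z)=I$ and head of length $N$ are exactly the products $uw$ with $u\in W(N,I)$ and $w\in\Omega_I$, and the head of such a product is $u$.

Thus, for $u,v\in W(N,I)$, the operator $x_up_Iy_v$ replaces the head $v$ by $u$ in the configurations $z$ with head $v$ and $I(z)=I$. It kills all other configurations. For each pair $(N,I)$, these operators form a system of matrix units, and the systems for different pairs are orthogonal. Let $D$ be the span of $1$ and of the systems with $N\le6M$. It is a finite product of matrix algebras over $\F$.

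Whether $z$ is good depends only on its head $u$ and on $I=I(z)$. Indeed, for $i\in I$ the $i$-th stack is $u_i$. For $i\notin I$ it begins with $u_i0^K$. This prefix decides whether the stack begins with a word of $P_1$, and the stack begins with a word of $P_2$ exactly when $|u_i|+K>M$. We may therefore speak of good pairs $(u,I)$. Such a pair has $|u_i|<M$ for all $i$, so
$$1-e=\sum_{(u,I)\text{ good}}x_up_Iy_u\in D.$$

\textbf{Step 3.} \emph{Elements of depth at most $r$.} Let $(u,I)$ be good and let $|s|=|t|\le r$. We must show that $x_up_Iy_u\,x_sy_t\in D$. If $i\notin I$, then $|u_i|>r$, since otherwise $u_i0^K$ begins with a word of $P_1$. Hence, for $w\in\Omega_I$, the configuration $s$ is a prefix of $uw$ only if it is a prefix of $u$. So the product vanishes unless $u=su'$ for some $u'$, in which case it equals $x_up_Iy_{tu'}$.

It remains to check that $tu'\in W(|u|,I)$. For $i\notin I$, the word $u_i'$ is not empty, so it ends in $1$. Suppose that some $t_iu_i'$ contains $0^K$. This occurrence starts inside $t_i$, so $u_i'$ begins with $0^{K-r}$. Then $u_i=s_iu_i'$ begins with a word of $P_1$, which contradicts goodness.
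\end{proof}

\subsection{Linear dependence.}

\begin{lem}\label{L:room}
Let $a,a'\in R$. There are $n\ge0$, elements $\xi,\xi'\in T_n$ and $\eta\in T_{-n}$ such that $a\xi+a'\xi'=0$ and at least one of $\eta\xi$, $\eta\xi'$ equals $1$.
\end{lem}

\begin{proof}
Let $a,a'$ have depth at most $r$. Let $\mathcal V_N'\subset\mathcal V_N$ be spanned by the configurations all of whose stacks have length at least $r$. For $N\ge6r$, its dimension is $2^N\binom{N-6r+5}{5}$. Fix $N$ such that $2\dim\mathcal V_N'>\dim\mathcal V_N$. Then there are $\zeta,\zeta'\in\mathcal V_N'$, not both zero, with $a(\zeta)+a'(\zeta')=0$.

Extend $u\mapsto x_u$ linearly to $\mathcal V$. If all stacks of $u$ have length at least $r$, then $ax_u=x_{a(u)}$ by Lemma \ref{L:basis}(ii), and likewise for $a'$. Thus $ax_\zeta+a'x_{\zeta'}=0$.

Let $w=(0^N1,\dots,0^N1)$. We claim that $y_{uw}x_{vw}=0$ for distinct $u,v$ of length $N$. Choose $i$ with $u_i\ne v_i$. By Lemma \ref{L:basis}(ii), it is enough to see that neither of $u_i0^N1$ and $v_i0^N1$ is a prefix of the other. This is clear if they have the same length. Otherwise, the final $1$ of the shorter word faces the block $0^N$ of the longer one.

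Now take $\xi=x_\zeta x_w$, $\xi'=x_{\zeta'}x_w$ and $\eta=y_{uw}$, where $u$ is a configuration that occurs in $\zeta$ or $\zeta'$. The lemma holds with $n=N+|w|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sr}]
Suppose that $a_1R+a_2R+a_3R+a_4R=R$, and let $r$ bound the depths of the $a_j$. Apply Lemma \ref{L:room} to $a_2,a_3$. After exchanging these two elements if necessary, we get $\xi_2,\xi_3\in T_n$ and $\eta\in T_{-n}$ with $a_2\xi_2+a_3\xi_3=0$ and $\eta\xi_2=1$. Let $D$ and $e=\theta'\theta$ be given by Lemma \ref{L:blocks} for these $r$ and $n$. The elements $\iota_j=\xi_j\theta$ and $\rho=e\theta'\eta$ belong to $R$, and
\begin{equation}\label{E:room}
a_2\iota_2+a_3\iota_3=0,\qquad\rho\iota_2=e,\qquad e\rho=\rho.
\end{equation}

The elements $(1-e)a_1,\dots,(1-e)a_4,e$ lie in $D$ and generate $R$ as a right ideal. The right ideal that they generate in $D$ is $fD$ for some idempotent $f$, as $D$ is semisimple. Since $fR=R$, we have $f=1$. Semisimple rings have stable rank one \cite{Bas}. So there are $t_2,\dots,t_5\in D$ such that $(1-e)a+et_5$ is invertible, where
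$$a=a_1+a_2t_2+a_3t_3+a_4t_4.$$
If $c$ denotes the inverse, then
\begin{equation}\label{E:inverse}
(1-e)ac=1-e.
\end{equation}

The elements $a,a_2,a_3,a_4$ still generate $R$ as a right ideal, say $ab_1+a_2b_2+a_3b_3+a_4b_4=1$. Put
$$a_2'=a_2+a_4b_4\rho,\qquad h=e-\rho b_2e.$$
By \eqref{E:room}, we have $eh=h$, hence $\rho(b_2e+\iota_2h)=e$. Using \eqref{E:room} again,
$$ab_1e+a_2'(b_2e+\iota_2h)+a_3(b_3e+\iota_3h)=(ab_1+a_2b_2+a_3b_3)e+a_4b_4e=e.$$
So the right ideal $J=aR+a_2'R+a_3R$ contains $e$. By \eqref{E:inverse}, it also contains $1-e=ac-eac$. Hence $J=R$. Finally, $J$ is generated by $a_2'$, $a_3$ and
$$a-a_2't_2-a_3t_3=a_1+a_4(t_4-b_4\rho t_2).$$
These three elements have the required form.
\end{proof}

\section{Vanishing of \texorpdfstring{$K_2$}{K2}}\label{S:K}

\begin{prop}\label{P:K2}
We have $K_2(R)=0$.
\end{prop}

An algebra is \emph{locally matricial} if it is a directed union of finite products of matrix algebras over $\F$. We show that $R$ is Morita equivalent to a skew group ring of $\Z^5$ over such an algebra.

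\subsection{Skew group rings.}
The next lemma is a combination of known results.

\begin{lem}\label{L:FJ}
Let $C$ be a unital locally matricial algebra with an action of a finitely generated free abelian group $H$. There is an injection
$$K_2(C\rtimes H)\hookrightarrow H_2\big(H;K_0(C)\big),$$
natural with respect to equivariant unital homomorphisms.
\end{lem}

\begin{proof}
The ring $C[t_1,\dots,t_p]$ is a directed union of regular Noetherian subrings, and it is flat over each of them. So $C$ is regular supercoherent. For such a ring, the twisted Nil groups of every automorphism vanish in all degrees \cite{Wal}, \cite[Lemma~7.2]{ABC}. By the twisted Bass--Heller--Swan decomposition \cite{LSt}, the assembly map
$$H_*^Z(EZ;\mathbf K_C)\to K_*(C\rtimes Z)$$
is then an isomorphism for every cyclic subgroup $Z$ of $H$.

The group $H$ satisfies the $K$-theoretic Farrell--Jones conjecture with coefficients in additive categories \cite{BFL}, which covers skew group rings \cite{BR}. That is, the assembly map for $K_*(C\rtimes H)$ relative to the virtually cyclic subgroups of $H$ is an isomorphism. All these subgroups are cyclic. By the transitivity principle, see \cite{BFL}, the assembly map $H_*^H(EH;\mathbf K_C)\to K_*(C\rtimes H)$ is an isomorphism as well. This gives a natural spectral sequence
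$$E^2_{p,q}=H_p\big(H;K_q(C)\big)\Longrightarrow K_{p+q}(C\rtimes H).$$
We have $K_q(\F)=0$ for $q<0$ and for $q=1,2$. As $K$-theory is Morita invariant and commutes with finite products and directed unions, the same holds for $C$. Therefore $K_2(C\rtimes H)=E^\infty_{2,0}\subset E^2_{2,0}$.
\end{proof}

\subsection{Unfolding the grading.}
From now on $H=\{\mu\in\Z^6:|\mu|=0\}\cong\Z^5$. The algebra $R$ is graded by $H$. Let $M_H(R)$ be the non-unital algebra of $H\times H$ matrices over $R$ with finitely many non-zero entries. Let $A$ be the subalgebra of matrices whose $(g,g')$ entry is homogeneous of degree $g-g'$, for all $g,g'$. For $h\in H$, let $s_h$ be the infinite permutation matrix of the translation by $h$. Conjugation by these matrices defines an action of $H$ on $A$. Decomposing entries into homogeneous parts gives $M_H(R)=\bigoplus_{h}As_h$. In other words,
\begin{equation}\label{E:duality}
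A\rtimes H\cong M_H(R).
\end{equation}

\begin{lem}\label{L:A}
The algebra $A$ is locally matricial, and $K_0(A)$ is a free $\Z[H]$-module.
\end{lem}

\begin{proof}
Let $\mu\in\Z^6$ and $u,v\in\Omega$ with $|u|=|v|=|\mu|$, and let $I\subset\{1,\dots,6\}$. Denote by $[\mu;u,v]_I$ the matrix whose only non-zero entry is $x_uq_Iy_v$, in position $(\deg u-\mu,\deg v-\mu)$. We omit $I$ when it is empty. The matrices $[\mu;u,v]$ form a basis of $A$. For $i\notin I$, the definition of $q_I$ gives
\begin{equation}\label{E:expand}
[\mu;u,v]_I=[\mu;u,v]_{I\cup\{i\}}+\sum_{\alpha\text{ letter of stack }i}[\mu+\deg\alpha;u\alpha,v\alpha]_I.
\end{equation}

For $\nu\in\N^6$, let $A_\nu$ be the span of the $[\mu;u,v]$ with $\mu\le\nu$. It is finite dimensional, because only finitely many $\mu\le\nu$ have $|\mu|\ge0$. The algebra $A$ is the directed union of these spaces. Put $I(\mu)=\{i:\mu_i<\nu_i\}$. By \eqref{E:expand}, the element $[\mu;u,v]_{I(\mu)}$ differs from $[\mu;u,v]$ by basis elements with first entry $\mu'$ satisfying $\mu\le\mu'\le\nu$ and $\mu'\neq\mu$. So the elements $[\mu;u,v]_{I(\mu)}$ with $\mu\le\nu$ form a basis of $A_\nu$.

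We check that they are matrix units, with one block for each $\mu$. The product of $[\mu;u,v]_{I(\mu)}$ and $[\mu';u',v']_{I(\mu')}$ vanishes unless $\deg v-\mu=\deg u'-\mu'$. In that case its entry is
$$x_u\big(q_{I(\mu)}\,y_vx_{u'}\,q_{I(\mu')}\big)y_{v'}.$$
If $\mu_i<\mu_i'$ for some $i$, then $i\in I(\mu)$ and $|v_i|<|u_i'|$. The $i$-th stack is then not empty after applying $y_vx_{u'}$, so the bracket vanishes. By transposition, it also vanishes if $\mu_i>\mu_i'$ for some $i$. If $\mu=\mu'$, then $\deg v=\deg u'$. The bracket is then $q_{I(\mu)}$ if $v=u'$, and $0$ otherwise. Thus $A_\nu$ is a finite product of matrix algebras.

It follows that $K_0(A)$ is generated by the classes of the idempotents $[\mu;u,u]_I$. For $u=v$, the right side of \eqref{E:expand} is a sum of orthogonal idempotents. By induction on the size of $I$, the classes with $I=\varnothing$ already generate. The class $c_\mu$ of $[\mu;u,u]$ does not depend on $u$, since $[\mu;u,v][\mu;v,u]=[\mu;u,u]$.

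We claim that the $c_\mu$, for $|\mu|\ge0$, are linearly independent. Given $\lambda\in\Z^6$, consider the column vectors indexed by $H$ whose $g$-th entry is a combination of configurations of degree $\lambda+g$. They form a finite dimensional $A$-module. On it, the rank of $[\mu;u,u]$ is the number of configurations of degree $\lambda-\mu$. So rank defines a homomorphism $K_0(A)\to\Z$ that sends $c_\lambda$ to $1$, and sends $c_\mu$ to $0$ unless $\mu\le\lambda$. Given a non-trivial relation, we get a contradiction by choosing $\lambda$ minimal among the $\mu$ that occur in it.

Finally, $h\in H$ sends $c_\mu$ to $c_{\mu-h}$. So $H$ freely permutes a basis of $K_0(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:K2}]
Let $C=A\oplus\F$ be the algebra obtained by adjoining a unit to $A$. It is locally matricial, and $K_0(C)=K_0(A)\oplus K_0(\F)$. By Lemma \ref{L:A}, the projection $C\to\F$ induces an isomorphism on $H_2(H;K_0(-))$. By Lemma \ref{L:FJ}, the map
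\begin{equation}\label{E:inj}
K_2(C\rtimes H)\to K_2(\F[H])
\end{equation}
is injective.

The ring homomorphism $C\rtimes H\to\F[H]$ is split surjective, and its kernel is $M_H(R)$ by \eqref{E:duality}. This kernel has local units. Rings with local units satisfy excision in algebraic $K$-theory \cite{Sus}, so the kernel of \eqref{E:inj} is $K_2(M_H(R))$. By Morita invariance and passage to the directed union, this group is $K_2(R)$.
\end{proof}

\section{Growth in elementary groups}\label{S:growth}

Here we prove Proposition \ref{IP:growth}. Let $B$ be generated by $b_1,\dots,b_s$, and let $B_0$ be the linear span of $1,b_1,\dots,b_s$. It has at most $2^{s+1}$ elements.

\subsection{The generating set.}
We index the $2m$ coordinates by $\{1,\dots,m\}\times\{0,1\}$, and call $\{c\}\times\{0,1\}$ the \emph{column} $c$. In characteristic two, $E_{pq}(1)E_{qp}(1)E_{pq}(1)$ is the matrix of the transposition of $p$ and $q$. So $\EL_{2m}(B)$ contains all permutation matrices. We use three kinds of generators.
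\begin{itemize}
\item For $1\le i<m$, the permutation $\sigma_i$ exchanges $(i,\varepsilon)$ and $(i+1,\varepsilon)$, for both $\varepsilon=0$ and $\varepsilon=1$.
\item For a column $c$, let $L_c$ be the finite group $\{E_{(c,0),(c,1)}(b):b\in B_0\}$. We use the elements of $L_1$.
\item The group $P$ consists of all permutations of the four coordinates in the columns $m-1$ and $m$.
\end{itemize}
Let $U=\{\sigma_1,\dots,\sigma_{m-1}\}\cup L_1\cup P$. This finite set is symmetric and contains the identity.

\begin{lem}\label{L:generates}
The set $U$ generates $\EL_{2m}(B)$.
\end{lem}

\begin{proof}
The $\sigma_i$ generate all permutations of the columns. Every transposition of two coordinates is conjugate into $P$ by such a permutation. So $\langle U\rangle$ contains all permutation matrices, and hence all $E_{pq}(b)$ with $b\in B_0$. We conclude by the relations $E_{pq}(b)E_{pq}(b')=E_{pq}(b+b')$ and $[E_{pq}(b),E_{qr}(b')]=E_{pr}(bb')$, where $p,q,r$ are distinct.
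\end{proof}

\subsection{Counting products.}

\begin{lem}\label{L:count}
For every $n\ge1$,
$$|U^n|\le(2m)!\,\big(2^{s+3}m^2\big)^{m+n/(m-2)}.$$
\end{lem}

\begin{proof}
Let $g=g_1\cdots g_n$, where each $g_t$ is a generator of a specified kind. Let $\pi_t$ be the product, in order, of the generators of the first kind among $g_1,\dots,g_t$. We also view $\pi_t$ as a permutation of the columns. Then
$$g=h_1\cdots h_n\,\pi_n,$$
where $h_t=1$ if $g_t$ is of the first kind, and $h_t=\pi_tg_t\pi_t^{-1}$ otherwise. If $g_t$ is of the second kind, then $h_t\in L_c$ with $c=\pi_t(1)$, and we call $h_t$ an \emph{$L$-factor at $c$}. If $g_t$ is of the third kind, then $h_t$ permutes the coordinates of the columns $\pi_t(m-1)$ and $\pi_t(m)$. We call it a \emph{$P$-factor at} each of these two columns.

Call $\pi_t^{-1}(c)$ the \emph{position} of the column $c$ at time $t$. A generator of the first kind changes the positions of two columns by one, and the other generators change no position. So the total distance travelled by all the columns is at most $2n$.

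Fix $c$. The $P$-factors at $c$ cut the sequence of $L$-factors at $c$ into $k_c$ non-empty runs. Between two consecutive runs, the position of $c$ goes from $1$ to at least $m-1$ and back to $1$. So $c$ travels a distance of at least $2(m-2)(k_c-1)$. Summing over $c$, we obtain
$$\sum_ck_c\le m+\frac{n}{m-2}.$$

The group $L_c$ commutes with every factor that is not at $c$, as they act on disjoint sets of coordinates. Hence each run can be collected into a single element of $L_c$. After this, $g$ is a product of permutation matrices and of $\sum_ck_c$ elementary matrices with entries in $B_0$. Move the permutation matrices to the right. This writes $g$ as a product of at most $m+n/(m-2)$ matrices $E_{pq}(b)$ with $b\in B_0$, followed by one permutation matrix. There are at most $4m^2\cdot2^{s+1}$ such matrices $E_{pq}(b)$, and the identity is one of them. The estimate follows.
\end{proof}

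\begin{proof}[Proof of Proposition \ref{IP:growth}]
By Lemma \ref{L:generates}, $U$ is a generating set. Take logarithms in Lemma \ref{L:count}, divide by $n$ and let $n$ tend to infinity.
\end{proof}

\section{Self-similarity and the main theorem}\label{S:proof}

It remains to exhibit $R$, up to a finite factor, as a large matrix ring over an algebra with few generators.

\begin{prop}\label{P:split}
For every $\ell\ge1$, there is an isomorphism $R\cong F_\ell\times M_{2^\ell}(B_\ell)$, where $F_\ell$ is finite and $B_\ell$ is a unital algebra generated by at most $144+2(\ell+1)^5$ elements.
\end{prop}

\begin{proof}
The projection $z=\sum_{|u|<\ell}x_uq_{\{1,\dots,6\}}y_u$ onto the configurations of length less than $\ell$ belongs to $R$. It is central, since $R$ preserves lengths. The ring $F_\ell=zR$ is the product of the endomorphism algebras of the $\mathcal V_N$ with $N<\ell$, so it is finite.

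Let $\Sigma=\{\sigma\in\N^6:|\sigma|=\ell\}$. It has at most $(\ell+1)^5$ elements. For $\sigma\in\Sigma$, let $I(\sigma)=\{1,\dots,j-1\}$, where $j$ is the largest index with $\sigma_j>0$. For $b\in\{0,1\}^\ell$, let $u(\sigma,b)$ be the configuration of degree $\sigma$ whose stacks, read one after the other, spell $b$. Every configuration of length at least $\ell$ is uniquely of the form $u(\sigma,b)w$, where the stacks of $w$ in $I(\sigma)$ are empty. Indeed, $b$ consists of the first $\ell$ letters met when the stacks are read in order, and $\sigma$ records where they come from. Hence the elements
$$f_{bb'}=\sum_{\sigma\in\Sigma}x_{u(\sigma,b)}\,q_{I(\sigma)}\,y_{u(\sigma,b')},\qquad b,b'\in\{0,1\}^\ell,$$
are matrix units with $\sum_bf_{bb}=1-z$. Therefore $(1-z)R\cong M_{2^\ell}(B_\ell)$, where $B_\ell=fRf$ and $f=f_{0^\ell0^\ell}$.

Put $u_\sigma=u(\sigma,0^\ell)$ and $u_*=u_{(\ell,0,\dots,0)}$. The elements
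$$v_\sigma=x_{u_\sigma}q_{I(\sigma)}y_{u_*},\qquad v_\sigma'=x_{u_*}q_{I(\sigma)}y_{u_\sigma}$$
lie in $B_\ell$ and satisfy $\sum_\sigma v_\sigma v_\sigma'=f$. The map $\psi(r)=x_{u_*}ry_{u_*}$ from $R$ to $B_\ell$ is linear and multiplicative, and $\psi(1)=v_{(\ell,0,\dots,0)}$. Every $r\in B_\ell$ satisfies
$$r=\sum_{\sigma,\tau}v_\sigma\,(v_\sigma'rv_\tau)\,v_\tau',\qquad\text{with }v_\sigma'rv_\tau\in\psi(R).$$
So $B_\ell$ is generated by the $v_\sigma$, the $v_\sigma'$ and the images under $\psi$ of the $144$ generators in Proposition \ref{P:fp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IT:main}]
Let $n\ge6$ and $G=\EL_n(R)$.

(i) By Proposition \ref{P:sr} and Theorem \ref{T:quoted}(ii), the kernel of $\St_n(R)\to G$ is isomorphic to $K_2(R)$. It is trivial by Proposition \ref{P:K2}. Adding the relation $2=0$ to the presentation of Proposition \ref{P:fp} shows that $R$ is a finitely presented ring. So $G$ is finitely presented by Theorem \ref{T:quoted}(i).

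(ii) The group $G$ acts faithfully on $\mathcal V^n=\bigoplus_N\mathcal V_N^n$ and preserves each summand. The summands are finite sets, so $G$ is residually finite. It is infinite by Lemma \ref{L:basis}(iii), and it has property~(T) by Theorem \ref{T:quoted}(iii). Hence it is not amenable, and therefore it has exponential growth.

(iii) By Proposition \ref{P:split},
$$G\cong\EL_n(F_\ell)\times\EL_n\big(M_{2^\ell}(B_\ell)\big).$$
The first factor is finite. The second is the subgroup of $\EL_{n2^\ell}(B_\ell)$ generated by the $E_{pq}(b)$ with $p,q$ in different blocks of size $2^\ell$. Every other elementary matrix is a commutator of two of these. So the second factor is $\EL_{2m}(B_\ell)$, where $m=n2^{\ell-1}$. Let $U$ be the generating set of this factor given by Proposition \ref{IP:growth}, and put $U_\ell=\EL_n(F_\ell)\times U$. This is a finite symmetric generating set of $G$, and
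$$\omega(U_\ell)=\omega(U)\le\frac{\big(147+2(\ell+1)^5\big)\log2+2\log m}{m-2}.$$
The right side is decreasing in $m$, and $m\ge3\cdot2^\ell$. It is therefore at most $C\ell^52^{-\ell}$ for a universal constant $C$.
\end{proof}

\begin{thebibliography}{EMO05}

\bibitem[ABC09]{ABC} P.~Ara, M.~Brustenga and G.~Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. 2 (2009), 5--33.

\bibitem[BFL14]{BFL} A.~Bartels, F.~T.~Farrell and W.~L\"uck, \emph{The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. 27 (2014), 339--388.

\bibitem[BR07]{BR} A.~Bartels and H.~Reich, \emph{Coefficients for the Farrell--Jones conjecture}, Adv. Math. 209 (2007), 337--362.

\bibitem[BE15]{BE} L.~Bartholdi and A.~Erschler, \emph{Ordering the space of finitely generated groups}, Ann. Inst. Fourier 65 (2015), 2091--2144.

\bibitem[Bas64]{Bas} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. Inst. Hautes \'Etudes Sci. 22 (1964), 5--60.

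\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem[BG08]{BG} E.~Breuillard and T.~Gelander, \emph{Uniform independence in linear groups}, Invent. Math. 173 (2008), 225--263.

\bibitem[EJ10]{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem[EMO05]{EMO} A.~Eskin, S.~Mozes and H.~Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005), 1--30.

\bibitem[Gro81]{Gro} M.~Gromov, \emph{Structures m\'etriques pour les vari\'et\'es riemanniennes}, CEDIC, Paris, 1981.

\bibitem[Kha26]{Kha} H.~V.~Khanh, \emph{General linear and Steinberg groups over the Leavitt algebra $L_{\mathbb F_2}(1,2)$}, arXiv:2609.08428.

\bibitem[Kou98]{Kou} M.~Koubi, \emph{Croissance uniforme dans les groupes hyperboliques}, Ann. Inst. Fourier 48 (1998), 1441--1453.

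\bibitem[KM99]{KM} S.~Krsti\'c and J.~McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999), 175--183.

\bibitem[LS26]{LS} X.~Legaspi and M.~Steenbock, \emph{Uniform growth in small cancellation groups}, J. London Math. Soc. 113 (2026), e70526.

\bibitem[LSt16]{LSt} W.~L\"uck and W.~Steimle, \emph{A twisted Bass--Heller--Swan decomposition for the algebraic $K$-theory of additive categories}, Forum Math. 28 (2016), 129--174.

\bibitem[Man10]{Man} J.~Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. 19 (2010), 1468--1480.

\bibitem[Mat12]{Mat} H.~Matui, \emph{Homology and topological full groups of \'etale groupoids on totally disconnected spaces}, Proc. London Math. Soc. 104 (2012), 27--56.

\bibitem[Ope26]{OA} OpenAI, \emph{An infinite finitely presented residually finite $2$-group}, preprint, 2026, \texttt{github.com/openai/math}.

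\bibitem[Osi04]{Osi} D.~Osin, \emph{Algebraic entropy of elementary amenable groups}, Geom. Dedicata 107 (2004), 133--151.

\bibitem[SS26]{SS} R.~Sauer and E.~Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem[Sus95]{Sus} A.~A.~Suslin, \emph{Excision in integer algebraic $K$-theory}, Proc. Steklov Inst. Math. 208 (1995), 255--279.

\bibitem[ST81]{ST} A.~A.~Suslin and M.~S.~Tulenbaev, \emph{Stabilization theorem for the Milnor $K_2$-functor}, J. Soviet Math. 17 (1981), 1804--1819.

\bibitem[Wal78]{Wal} F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978), 135--256.

\bibitem[Wil04]{Wil} J.~S.~Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. 155 (2004), 287--303.

\end{thebibliography}

\end{document}
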